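\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\f}[1]{\mathfrak{#1}}
\title[Nori's problem for small subgroups]{Nori's problem for small subgroups of orthogonal and symplectic groups}
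\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom
\begin{abstract}
Let $G$ be an orthogonal or symplectic group over the real numbers, the complex numbers or the quaternions. Let $H$ be a standard subgroup of real rank at least three, not of type $D_3$ or $D_4$. We prove that every Zariski dense discrete subgroup of $G$ containing a lattice of $H$ is a lattice in $G$. The codimension of $H$ is arbitrary, and the lattice of $H$ may be cocompact. This solves a problem posed by Nori in 1983 for these pairs of groups.

As an application, we show that $\SO(p,q)$ contains cocompact lattices generated by two elements whenever $p$ and $q$ are sufficiently large. The proofs adapt the mechanism by which Bogachev deduced arithmeticity from a gap in the set of traces.
\end{abstract}
\maketitle

\section{Introduction}

Let $\F$ be $\R$, $\C$ or the quaternions $\HH$, and let $V$ be a finite-dimensional right vector space over $\F$ with a nondegenerate form $\langle\cdot,\cdot\rangle$. The form is symmetric or alternating if $\F=\R$ or $\C$, and hermitian or skew-hermitian if $\F=\HH$. For a nondegenerate subspace $W\subset V$, let $G(W)$ be the identity component of the isometry group of $W$, acting trivially on $W^\perp$. Thus $G(V)$ is one of
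$$
\SO(p,q)^\circ,\quad \SO_n(\C),\quad \Sp_{2n}(\R),\quad \Sp_{2n}(\C),\quad \Sp(p,q),\quad \SO^*(2n).
$$
We call $G(W)$ a \emph{standard subgroup} of $G(V)$. Its real rank is the Witt index $\rho(W)$. Consider the condition
\begin{equation}\label{eq:hyp}
\rho(W)\ge3,\qquad\text{and}\quad \dim W\notin\{6,8\}\ \text{ if the form is symmetric.}
\end{equation}

\begin{theorem}\label{thm:main}
Let $W\subset V$ be a nondegenerate subspace satisfying \eqref{eq:hyp}, and let $\Gamma<G(V)$ be a Zariski dense discrete subgroup. If $\Gamma$ contains a lattice of $G(W)$, then $\Gamma$ is a lattice in $G(V)$.
\end{theorem}

Nothing is assumed about $\dim V$. For example, fix any lattice in $\Sp_6(\R)$ or in $\SO(4,3)^\circ$. Then a Zariski dense discrete group containing it, in any larger $\Sp_{2n}(\R)$ or $\SO(p,q)^\circ$ respectively, is a lattice, and hence is arithmetic by Margulis's theorem. In particular, no thin subgroup of an arithmetic lattice in these groups contains such a lattice.

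In 1983 Nori asked for conditions on an algebraic subgroup $H$ of a real semisimple group $G$ which force every Zariski dense discrete subgroup meeting $H$ in a lattice to be a lattice in $G$; see \cite[Problem 1]{CV} and \cite[Question 8.3]{Fisher}. For horospherical $H$ in higher rank this was a conjecture of Margulis. Oh \cite{Oh} proved most cases, and Benoist and Miquel \cite{BM} proved it in general. For simple $H$ of higher rank the conclusion can fail: Danciger, Gu\'eritaud and Kassel \cite{DGK} found counterexamples in which $H=\SL_d(\R)$ acts on $S^2\R^d\oplus\R$.

The closest earlier work is that of Chatterji and Venkataramana \cite{CV}. They proved that $\Gamma$ is superrigid if $H$ has higher rank and acts on $G/AN$ with noncompact isotropy groups at all points, where $G=KAN$ is an Iwasawa decomposition. They also proved that $\Gamma$ is a lattice if it contains a finite-index subgroup of the corner copy of $\SL_3(\Z)$ in $\SL_n(\R)$, or of $\Sp_4(\Z)$ in $\Sp_{2n}(\R)$, and they suggested that an orthogonal analogue should hold. Their proofs of finite covolume use the unipotent elements of these particular lattices.

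Theorem~\ref{thm:main} concerns all lattices of $H=G(W)$, including the cocompact ones, which have no nontrivial unipotent elements. It also lies far outside the range of the isotropy condition. Once $\rho(V)\ge\dim W$, a generic isotropic subspace of dimension $\dim W$ projects injectively to both $W$ and $W^\perp$, so $H$ acts freely on a dense open subset of the Furstenberg boundary of $G$.

Our starting point is Bogachev's proof of the positive trace gap conjecture \cite{Bogachev}. There a linear identity rewrites differences of traces in a lattice $\Delta$ as twisted traces $\tr(\delta A)$, $\delta\in\Delta$. By the theorems of Ratner and Shah, these are dense unless $A$ is a hidden symmetry of $\Delta$. A gap therefore produces hidden symmetries, and a rigidity theorem turns them into arithmeticity.

We follow the same three steps, although we do not use the square roots of \cite{Bogachev}, and our gap is not a hypothesis. If $\Gamma$ is not cocompact, then the $\Gamma$-orbit of some isotropic frame stays away from zero. Suppose for illustration that $\F=\R$ and that the frame is a single vector $v$. Put $E=W^\perp$ and $\Delta=\Gamma\cap H$. For $x\in V$ and $\delta\in\Delta$, we have
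\begin{equation}\label{eq:twisted}
\langle x,\delta v\rangle=\langle p_Ex,p_Ev\rangle+\tr(\delta A),
\qquad A=p_Wv\otimes\langle p_Wx,\cdot\,\rangle,
\end{equation}
where $p_E$ and $p_W$ are the orthogonal projections. If $\Delta p_Wv$ were dense in its level set, then in small codimension the twisted traces could cancel the constant terms. This would move $v$ into a $\Gamma$-translate of $W$, where a cocompact conjugate of $\Delta$ contracts it to zero. So the gap forces the other alternative in Ratner's theorem, and $\Delta$ contains a lattice of the stabilizer of $v$. These hidden symmetries produce a lattice in a horospherical subgroup, and the theorem of Benoist--Miquel applies.

This argument needs $W$ to have small codimension. To remove the restriction, we enlarge $W$ two dimensions at a time, using elements $\delta\in\Delta$ for which $\delta-1$ has rank two. An induction of this shape, with root unipotents, appears in \cite{CV}. We use semisimple elements, which are also available in cocompact lattices.

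\medskip

Theorem~\ref{thm:main} gives a way to generate cocompact arithmetic groups. Sharma and Venkataramana \cite{SV} proved that every nonuniform arithmetic group of higher rank has a three-generator subgroup of finite index. Meiri \cite{Meiri}, answering a question of Lubotzky, showed that two generators suffice for every finite-index subgroup of $\SL_n(\Z)$, $n\ge3$. Both constructions rest on unipotent elements. We obtain the following cocompact counterpart.

\begin{theorem}\label{thm:two}
Let $K\ne\Q$ be a totally real subfield of $\R$ of finite degree, and let $\theta\in\OO_K$ be positive, with all its other conjugates negative. Put
$$
f_{p,q}=x_1^2+\dots+x_p^2-\theta(y_1^2+\dots+y_q^2).
$$
There is a constant $n_0=n_0(K,\theta)$ such that, for all $p,q\ge n_0$, the cocompact lattice $\SO(f_{p,q};\OO_K)$ has a subgroup of finite index generated by two elements.
\end{theorem}

\begin{remark}
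Theorem~\ref{thm:main} fails in general for standard subgroups of rank one; see Section~\ref{sec:example}. We do not settle rank two, the two dimensions excluded in \eqref{eq:hyp}, or the special linear and unitary groups. Theorem~\ref{thm:two} provides one two-generator subgroup of finite index. We do not prove that such subgroups exist at every congruence level.
\end{remark}

\subsection*{Organization of the paper} Section~\ref{sec:prelim} collects facts about forms, arithmetic lattices and orbit closures. In Section~\ref{sec:gaps} we construct the gap and the hidden symmetries. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:two} in Section~\ref{sec:two}. Section~\ref{sec:example} contains the rank one example.

\section{Preliminaries}\label{sec:prelim}

\subsection{Forms and isometry groups}\label{subsec:forms}

Subspaces and dimensions are taken over $\F$. The Zariski topology is always that of the underlying real algebraic varieties. We denote Lie algebras by the corresponding gothic letters.

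Let $U$ be nondegenerate. A subspace of codimension $r$ in $U$ contains a totally isotropic subspace of dimension at least $\rho(U)-r$. Suppose that $\rho(U)\ge1$ and $\dim U\ge3$. Then $G(U)$ is semisimple without compact factors and is generated by unipotent one-parameter subgroups. It is transitive on isotropic lines, and it spans $\End_\F(U)$ over $\R$. Its Lie algebra is simple if $\dim U\ge5$.

For a nonzero totally isotropic subspace $I\subset U$, let $N_U(I)$ be the unipotent radical of the stabilizer of $I$ in $G(U)$. This is a horospherical subgroup. We write $N(I)=N_V(I)$ and $\bar V=I^\perp/I$. The identity component of the pointwise stabilizer of $I$ in $G(V)$ is
$$
Q(I)\cong G(\bar V)\ltimes N(I).
$$
If $\bar V\ne0$, then $\f n(I)/[\f n(I),\f n(I)]\cong\Hom_\F(\bar V,I)$. The image of $\f n_U(I)$ in this space consists of the maps which factor through the orthogonal projection of $\bar V$ to $(U\cap I^\perp)/I$. Recall that a subalgebra of a nilpotent Lie algebra which maps onto its abelianization is the whole algebra.

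The $G(V)$-orbit of a nondegenerate subspace $U$ is open in the Grassmannian, which is an irreducible variety. Consequently, if $\Gamma$ is Zariski dense, we can make $\gamma U$, $\gamma\in\Gamma$, satisfy any finite list of nonempty Zariski open conditions.

\subsection{Orbit closures and rigidity theorems}\label{subsec:tools}

The following theorem plays the role of the double-coset lemma in \cite{Bogachev}. See \cite{Ratner} for the first assertion, and \cite[Theorem 1.1]{RatnerMeasure} and \cite[\S2]{DM} for the second.

\begin{theorem}[Ratner]\label{thm:ratner}
Let $\Delta$ be a lattice in a connected semisimple linear Lie group $H$. If $S<H$ is generated by unipotent one-parameter subgroups, then $\overline{\Delta S}=\Delta L$ for a closed connected subgroup $L\supset S$ in which $\Delta\cap L$ is a lattice. As $S$ varies, only countably many subgroups $L$ occur.
\end{theorem}

\begin{theorem}[Benoist--Miquel \cite{BM}]\label{thm:bm}
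Let $G$ be a simple real algebraic Lie group of real rank at least two. A Zariski dense discrete subgroup of $G$ which contains a lattice of a nontrivial horospherical subgroup is a lattice in $G$.
\end{theorem}

Besides the Borel density theorem, we need the following standard facts. In (a)--(c), the group $N$ is connected and unipotent, and $M$ is connected semisimple without compact factors.
\begin{enumerate}
\item[(a)] A discrete subgroup of $N$ is a lattice in its Zariski closure \cite[Theorem 2.1]{Rag}.
\item[(b)] A Zariski dense discrete subgroup of $M\ltimes N$ has discrete image in $M$. Indeed, the closure of the image has solvable identity component by Auslander's theorem \cite[Theorem 8.24]{Rag}, and the Lie algebra of this component is an ideal.
\item[(c)] A lattice in $M\ltimes N$ meets $N$ in a lattice \cite[Corollary 8.28]{Rag}.
\item[(d)] If $\Gamma<G$ is discrete and $\Gamma\cap H$ is a lattice in a closed subgroup $H$, then $\Gamma H$ is closed \cite[Theorem 1.13]{Rag}.
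\item[(e)] The image of a lattice in a simple Lie group of real rank at least two, under any real linear representation, has semisimple Zariski closure \cite[Chapter IX, Theorem 6.15]{Margulis}.
\end{enumerate}

\subsection{Arithmetic lattices}\label{subsec:arith}

Let $W$ satisfy \eqref{eq:hyp}, and let $\Delta$ be a lattice in $G(W)$. Margulis's arithmeticity theorem and the classification of forms of classical groups give the following description; see \cite[Chapter 18]{Morris}. The dimensions excluded in \eqref{eq:hyp} are those in which further forms exist.

There are a number field $K$ and a central simple $K$-algebra $\mathcal A\subset\End_\F(W)$, dense and stable under taking adjoints, such that $\Delta$ is commensurable with the group of isometries in an order of $\mathcal A$. We have $\mathcal A\cong M_j(D)$, where $D$ is $K$ or a quaternion division algebra over $K$. The involution on $\mathcal A$ is adjoint to a form on $D^j$. This form is symmetric or alternating if $D=K$, and hermitian or skew-hermitian otherwise. Its isometry group is compact at all archimedean places except the given one. Hence $K$ has only one archimedean place if the form is isotropic over $K$, and this isotropy holds when $\Delta$ is not cocompact.

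Call a subspace of $W$ \emph{rational} if it is the image of an element of $\mathcal A$. Rational subspaces correspond to $D$-subspaces of $D^j$. They are closed under sums and intersections, and they include the kernels of elements of $\mathcal A$.

\begin{lemma}\label{lem:plane}
There are a nondegenerate plane $W_1\subset W$ and an element $X\in\f g(W_1)$, invertible on $W_1$, which belongs to the Lie algebra of the Zariski closure of $\Delta\cap G(W_1)$.
\end{lemma}

\begin{proof}
The algebra $\mathcal A$ is dense and contains an element of rank two, so rational planes are dense in the Grassmannian. The hyperbolic planes form a nonempty open set, so we can choose a rational hyperbolic plane $W_1$.

If the form is not symmetric, then $G(W_1)$ is semisimple and $\Delta\cap G(W_1)$ is a lattice in it. Its Zariski closure contains the noncompact factors of $G(W_1)$. We take for $X$ the map acting by $1$ and $-1$ on a hyperbolic basis.

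If the form is symmetric, then $\SO(W_1)$ is a one-dimensional $K$-torus, and we may assume that it is anisotropic. Indeed, if it splits, then $D=K$, and $K$ is $\Q$ or imaginary quadratic. By the Hasse--Minkowski theorem we can then replace $W_1$ by a rational plane carrying the form $x^2-2y^2$. The integral points of an anisotropic torus are cocompact, so $\Delta\cap G(W_1)$ is infinite. Every nonzero element of $\f g(W_1)$ is invertible on $W_1$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:cusp}
Suppose that $\Delta$ is not cocompact. Let $U\subset W$ be nondegenerate of codimension at most two, and suppose that $\Delta\cap G(U)$ is a lattice in $G(U)$.
\begin{enumerate}
\item There is a totally isotropic subspace $0\ne I\subset U$ such that $\Delta\cap N_U(I)$ is a lattice in $N_U(I)$.
\item For every such $I$, the group $\Delta\cap N_W(I)$ is a lattice in $N_W(I)$.
\end{enumerate}
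\end{lemma}

\begin{proof}
By Borel density, $U$ is the sum of the images of the maps $\delta-1$ with $\delta\in\Delta\cap G(U)\cap\mathcal A$. Hence it is rational. The corresponding form over $D$ is isotropic at the unique archimedean place of $K$, since $\rho(U)\ge1$. By \eqref{eq:hyp}, it is of one of the following kinds: alternating; symmetric of dimension at least five; hermitian of dimension at least two; or skew-hermitian of dimension at least four. Such forms are isotropic at all finite places and satisfy the Hasse principle for isotropy \cite[Chapters 6 and 10]{Scharlau}. Thus $U$ contains a nonzero rational totally isotropic subspace $I$. The group $N_U(I)$ is unipotent and defined over $K$, so its integral points form a lattice. This proves (1).

In (2), the group $\Theta=\Delta\cap N_U(I)\cap\mathcal A$ is Zariski dense in $N_U(I)$. Therefore $I$ is the intersection of the fixed space of $\Theta$ with the sum of the images of the maps $u-1$, $u\in\Theta$. So $I$ is rational, and $N_W(I)$ is defined over $K$.
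\end{proof}

\section{Gaps and hidden symmetries}\label{sec:gaps}

Throughout this section, $G=G(V)$, $H=G(W)$, $E=W^\perp$ and $k=\dim E$. We assume that
\begin{equation}\label{eq:small}
1\le k<\rho(W).
\end{equation}
In particular, $\dim W\ge2k+2$. The group $\Gamma<G$ is discrete and Zariski dense, and $\Delta=\Gamma\cap H$ is cocompact in $H$. We also assume that $\Gamma$ is \emph{not} cocompact in $G$.

\subsection{Gap subspaces}

Fix a Euclidean norm on $V$, and use operator norms for linear maps. A nonzero totally isotropic subspace $I\subset V$ is a \emph{gap subspace} if
$$
\inf_{\gamma\in\Gamma}\|\gamma|_I\|>0.
$$

\begin{lemma}\label{lem:exist}
Gap subspaces exist.
\end{lemma}

\begin{proof}
Every coset $\Gamma g$ contains an element of minimal norm. These minima are unbounded, since $\Gamma\backslash G$ is not compact. Thus there are $g_j\in G$ with $\|g_j\|\to\infty$ and $\|\gamma g_j\|\ge\|g_j\|$ for all $\gamma\in\Gamma$. Let $B$ be a limit point of $g_j/\|g_j\|$. Then $\|B\|=1$ and $\|\gamma B\|\ge1$ for all $\gamma$. Moreover,
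$$
\langle Bv,Bw\rangle=\lim\|g_j\|^{-2}\langle v,w\rangle=0.
$$
Hence the image of $B$ is a gap subspace.
\end{proof}

Fix a gap subspace $I_0$ of the smallest possible dimension $r$, and put
$$
\NN=\overline{\{\gamma|_{I_0}\mid\gamma\in\Gamma\}}\subset\Hom_\F(I_0,V).
$$
This set is closed, $\Gamma$-invariant and bounded away from zero. For $\varphi\in\NN$, the image $I_\varphi=\varphi(I_0)$ is totally isotropic. It is a gap subspace, because $\|\gamma\varphi\|\le\|\gamma|_{I_\varphi}\|\,\|\varphi\|$. By the minimality of $r$, every $\varphi\in\NN$ is injective.

\begin{lemma}\label{lem:transverse}
For every $\varphi\in\NN$, we have $I_\varphi\cap W=0$. In particular, $r\le k$.
\end{lemma}

\begin{proof}
Suppose that $0\ne z\in I_\varphi\cap W$, and choose an isotropic vector $z'\in W$ with $\langle z',z\rangle=1$. For $t>0$, let $h_t\in H$ multiply $z$ by $t^{-1}$ and $z'$ by $t$, and fix their orthogonal complement. If $v\perp z$, then $h_tv\to v-z\langle z',v\rangle$ as $t\to\infty$. Since $I_\varphi\perp z$, the maps $h_t\varphi$ converge to a map $\psi$ which is not injective.

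Write $h_t=c_t\delta_t$, with $\delta_t\in\Delta$ and $c_t$ in a fixed compact subset of $H$. Along a subsequence, $\delta_t\varphi$ converges to $c^{-1}\psi$ for some $c\in H$. This limit is a noninjective element of $\NN$, a contradiction.
\end{proof}

\subsection{Stabilizers of frames}

Let $\varphi:I_0\to V$ be injective with totally isotropic image. All such maps form one $G$-orbit, by Witt's theorem and the inequality $r<\rho(V)$. Call $\varphi$ \emph{regular} if $p_W\varphi$ is injective and the form on $p_W(I_\varphi)$ is nondegenerate. If the form is alternating and $r$ is odd, we require a one-dimensional radical instead.

Regularity is a Zariski open condition. It is nonempty: take an $r$-dimensional subspace of $E$ on which the form has maximal rank, and take the graph of an embedding of it in $W$ which reverses the sign of the form. Such an embedding exists because $r\le\rho(W)$.

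For regular $\varphi$, put $S_\varphi=(H\cap Q(I_\varphi))^\circ$ and $U_\varphi=W\cap I_\varphi^\perp$. In the nondegenerate case,
$$
S_\varphi=G(U_\varphi),\qquad \rho(U_\varphi)\ge\rho(W)-r\ge1,\qquad \dim U_\varphi\ge3.
$$
In the remaining case, $S_\varphi$ is the semidirect product of a nontrivial symplectic group and a Heisenberg group. In both cases $S_\varphi$ is generated by unipotent one-parameter subgroups, and its dimension does not depend on $\varphi$.

The Lie algebra $\f s_\varphi$ is the kernel of the map $\f h\ni T\mapsto T\varphi$, whose rank is constant on the regular set. This gives the following observation.
\begin{itemize}
\item[$(\ast)$] For regular $\varphi$ and a subspace $\f a\subset\f g$, the inclusion $\f s_\varphi\subset\f a$ is equivalent to the vanishing of finitely many minors, which are polynomials in $\varphi$ and in the coefficients of a system of linear equations for $\f a$.
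\end{itemize}

We say that $g\in G$ is \emph{regular for} $\varphi$ if $g^{-1}\varphi$ is regular. In that case we put $S(g,\varphi)=gS_{g^{-1}\varphi}g^{-1}\subset Q(I_\varphi)$.

\begin{lemma}\label{lem:span}
The Lie algebras $\f s(\gamma,\varphi)$, where $\gamma\in\Gamma$ is regular for $\varphi$, span $\f q(I_\varphi)$.
\end{lemma}

\begin{proof}
Write $I=I_\varphi$, and let $\f a$ be the span. By $(\ast)$ and Zariski density, $\f a$ contains $\f s(g,\varphi)$ for every $g\in G$ which is regular for $\varphi$. For $q\in Q(I)$ we have $S(qg,\varphi)=qS(g,\varphi)q^{-1}$. Thus $\f a$ is an ideal of $\f q(I)$.

This ideal maps onto $\f g(\bar V)$. If $r=k$, each $S(g,\varphi)$ already maps isomorphically onto $G(\bar V)$. If $r<k$, then $\dim\bar V\ge k+4$, so $\f g(\bar V)$ is simple, and the image of $\f a$ is a nonzero ideal in it. It follows that $[\f a,\f n(I)]\subset\f a\cap\f n(I)$ maps onto $\Hom_\F(\bar V,I)$. Hence $\f a$ contains $\f n(I)$.
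\end{proof}

For regular $\varphi\in\NN$, let $L_\varphi<H$ be the group which Theorem~\ref{thm:ratner} associates with $S_\varphi$. Since $S_\varphi$ fixes $\varphi$, we have $\Delta S_\varphi\varphi\subset\NN$, and therefore
\begin{equation}\label{eq:hull}
L_\varphi\,\varphi\subset\NN.
\end{equation}
By a \emph{family} we mean a real analytic map $F:Y\to\NN$ from a connected manifold. The next lemma shows that a family can be moved inside $\NN$ by the stabilizer of any one of its members.

\begin{lemma}\label{lem:propagate}
If $F:Y\to\NN$ is a family and $\psi\in F(Y)$, then $Q(I_\psi)F(Y)\subset\NN$.
\end{lemma}

\begin{proof}
We first prove that $S(\gamma,\psi)F(Y)\subset\NN$ whenever $\gamma\in\Gamma$ is regular for $\psi$. Replacing $F$ by $\gamma^{-1}F$, we may assume that $\gamma=1$. Then $\psi$ is regular, so by analyticity $F(y)$ is regular for almost every $y$.

Let $L$ be one of the countably many subgroups in Theorem~\ref{thm:ratner}. By $(\ast)$, for regular $F(y)$ the inclusion $\f s_{F(y)}\subset\f l$ is expressed by the vanishing of analytic functions defined on all of $Y$. If these functions vanish identically, then $S_\psi\subset L$. Otherwise the inclusion holds only on a null set. Discarding countably many null sets, we find that $S_\psi\subset L_{F(y)}$ for almost every $y$. Then \eqref{eq:hull} gives $S_\psi F(y)\subset\NN$. Since $\NN$ is closed, this holds for all $y$.

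The map $(s,y)\mapsto sF(y)$ on $S(\gamma,\psi)\times Y$ is thus another family whose image contains $\psi$. We can repeat the argument with this family and another element $\gamma$. Consequently, any finite product of elements of the groups $S(\gamma,\psi)$ sends $F(Y)$ into $\NN$. These groups generate $Q(I_\psi)$ by Lemma~\ref{lem:span}.
\end{proof}

\begin{proposition}\label{prop:hidden}
For every regular $\varphi\in\NN$, the group $\Delta\cap S_\varphi$ is a cocompact lattice in $S_\varphi$, and $U_\varphi$ is nondegenerate.
\end{proposition}

\begin{proof}
We claim that all members of a family have the same image. Suppose instead that $\chi$ and $\psi$ belong to one family and that $z\in I_\chi\setminus I_\psi$. After translating the family by an element of $\Gamma$, we may assume that $\psi$ is regular. Put $I=I_\psi$. We will find $q\in Q(I)$ with $qz\in W$. Since $q\chi\in\NN$ by Lemma~\ref{lem:propagate}, this contradicts Lemma~\ref{lem:transverse}.

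First suppose that $z\perp I$. The space $U_\psi$ contains a nonzero isotropic vector $w$, and $w\notin I$ by Lemma~\ref{lem:transverse}. The group $G(\bar V)$ is transitive on isotropic lines of $\bar V$, and $N(I)$ changes the $I$-component of a vector of $I^\perp\setminus I$ arbitrarily. So some $q\in Q(I)$ sends $z\F$ to $w\F$.

Now suppose that $z\not\perp I$. There is an isotropic vector $w\in W$ with
$$
\langle v,w\rangle=\langle v,z\rangle\qquad\text{for all }v\in I.
$$
Indeed, these linear equations have a solution $w_0\in W$, because $p_W$ is injective on $I$. This suffices if the form is alternating. Otherwise take $w_0\in p_W(I)$. The nondegenerate isotropic space $U_\psi$ contains a vector $a$ with $\langle a,a\rangle=-\langle w_0,w_0\rangle$, and we put $w=w_0+a$.

By Witt's theorem, an isometry fixing $I$ pointwise sends $z$ to $w$. Choose a totally isotropic complement of $I^\perp$ which contains $z$. The isometries fixing both $I$ and this complement pointwise form a Levi factor of the full pointwise stabilizer of $I$, and they fix $z$. Hence our isometry can be chosen in $N(I)$. This proves the claim.

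Apply the claim to the family $l\mapsto l\varphi$ on $L_\varphi$, given by \eqref{eq:hull}. It shows that $L_\varphi$ preserves $I_\varphi$. For $l\in H$ we have $p_El\varphi=p_E\varphi$, and $p_E$ is injective on $I_\varphi$ by Lemma~\ref{lem:transverse}. Therefore $L_\varphi$ fixes $\varphi$, and $L_\varphi=S_\varphi$. Thus $\Delta\cap S_\varphi$ is a lattice in $S_\varphi$. It is cocompact, because $\Delta S_\varphi$ is closed and $\Delta\backslash H$ is compact.

If $U_\varphi$ were degenerate, then $S_\varphi$ would have a nontrivial unipotent radical. Fact (c) would then give a nontrivial unipotent element of $\Delta$, which is impossible in a cocompact lattice of $H$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We keep the notation $G=G(V)$, $H=G(W)$, $E=W^\perp$ and $k=\dim E$. In this section $\Gamma<G$ is Zariski dense and discrete, and $\Delta=\Gamma\cap H$ is a lattice in $H$.

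\subsection{Small codimension}

\begin{proposition}\label{prop:uniform}
If \eqref{eq:small} holds and $\Delta$ is cocompact in $H$, then $\Gamma$ is a lattice in $G$.
\end{proposition}

\begin{proof}
We argue by induction on $k$. Since $\dim V\ge3k+2\ge5$, the group $G$ is simple, and its real rank is at least two. We may assume that $\Gamma$ is not cocompact, so Section~\ref{sec:gaps} applies. Fix a regular $\varphi\in\NN$, and write
$$
I=I_\varphi,\qquad Q=Q(I),\qquad N=N(I),\qquad \Gamma_Q=\Gamma\cap Q.
$$
By Theorem~\ref{thm:bm}, it suffices to prove that $\Gamma\cap N$ is a lattice in $N$.

Let $\gamma\in\Gamma$ be regular for $\varphi$. Proposition~\ref{prop:hidden}, applied to $\gamma^{-1}\varphi$, shows that $\Gamma_Q$ contains a lattice of the semisimple group $S(\gamma,\varphi)$. By Borel density and Lemma~\ref{lem:span}, $\Gamma_Q$ is Zariski dense in $Q$. Let $\pi:Q\to G(\bar V)$ be the projection. The group $\bar\Gamma=\pi(\Gamma_Q)$ is Zariski dense, and it is discrete by fact (b).

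Let $N'$ be the Zariski closure of $\Gamma\cap N$. It is normalized by $\Gamma_Q$, and hence by $Q$. In view of fact (a), we must show that $N'=N$.

The space $U_\varphi$ embeds isometrically in $\bar V$, with image $\bar U$ of codimension $k-r$. The projection $\pi$ identifies $S_\varphi$ with $G(\bar U)$. So $\bar\Gamma$ contains the cocompact lattice $\pi(\Delta\cap S_\varphi)$ of $G(\bar U)$.

If $r=k$, then $\bar U=\bar V$, and this lattice has finite index in $\bar\Gamma$. Hence $(\Delta\cap S_\varphi)(\Gamma\cap N)$ has finite index in $\Gamma_Q$. Taking Zariski closures gives $\dim S_\varphi+\dim N'\ge\dim Q$, and therefore $N'=N$.

If $r<k$, then $\rho(\bar U)\ge\rho(W)-r>k-r\ge1$. By induction, $\bar\Gamma$ is a lattice in $G(\bar V)$, which is simple of real rank at least two. The kernel of $\Gamma_Q\to Q/N'$ is $\Gamma\cap N$, so we obtain a homomorphism $\bar\Gamma\to Q/N'$ with Zariski dense image. By fact (e), the group $Q/N'$ is semisimple. Hence its unipotent radical $N/N'$ is trivial.
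\end{proof}

\begin{proposition}\label{prop:nonuniform}
Suppose that $W$ satisfies \eqref{eq:hyp}, that $k\in\{1,2\}$, and that $\Delta$ is not cocompact in $H$. Then $\Gamma$ is a lattice in $G$.
\end{proposition}

\begin{proof}
Choose $\gamma\in\Gamma$ such that $E+\gamma E$ is nondegenerate of dimension $2k$. Then $U=W\cap\gamma W$ is nondegenerate of codimension $k$ in $W$, and $W+\gamma W=V$. The group
$$
S=G(U)=(H\cap\gamma H\gamma^{-1})^\circ
$$
is generated by unipotent one-parameter subgroups. Write $\overline{\Delta S}=\Delta L$ as in Theorem~\ref{thm:ratner}.

By fact (d), the countable set $\Gamma H/H$ is closed in $G/H$. Since $S$ fixes the point $\gamma H$, this set contains the connected orbit $L\gamma H/H$. Hence $L$ fixes $\gamma H$, and $L=S$. Thus $\Gamma\cap S$ is a lattice in $S$, and it lies in both $\Delta$ and $\gamma\Delta\gamma^{-1}$.

Lemma~\ref{lem:cusp}(1) gives a nonzero totally isotropic $I\subset U$ such that $\Gamma$ meets $N_U(I)$ in a lattice. Apply Lemma~\ref{lem:cusp}(2) to $\Delta$ and to $\gamma\Delta\gamma^{-1}$. We find that $\Gamma$ contains lattices of $N_W(I)$ and of $N_{\gamma W}(I)$. Since $I\subset U$ and $W+\gamma W=V$, we have
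$$
(W\cap I^\perp)+(\gamma W\cap I^\perp)=I^\perp.
$$
So these two unipotent groups generate $N(I)$. The group $\Gamma\cap N(I)$ is therefore Zariski dense in $N(I)$, and it is a lattice there by fact (a). Theorem~\ref{thm:bm} completes the proof.
\end{proof}

\subsection{Arbitrary codimension}

\begin{proposition}\label{prop:enlarge}
Suppose that $W$ satisfies \eqref{eq:hyp} and that $k\ge2$. There is a nondegenerate subspace $V'\supset W$ with $\dim V'=\dim W+2$ such that $\Gamma\cap G(V')$ is Zariski dense in $G(V')$.
\end{proposition}

\begin{proof}
Take $W_1$ and $X$ from Lemma~\ref{lem:plane}. Choose $\gamma\in\Gamma$ so that $W_1'=\gamma W_1$ satisfies two conditions: the space $V'=W+W_1'$ is nondegenerate of dimension $\dim W+2$, and $W_1'\cap E=0$. Both conditions are Zariski open. The first holds for a nondegenerate plane in $E$, and the second for a plane in $W$, so both are nonempty.

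The group $\Gamma\cap G(V')$ contains $\Delta$ and $\gamma(\Delta\cap G(W_1))\gamma^{-1}$. Hence the Lie algebra $\f l$ of its Zariski closure contains $\f h$ and $X'=\gamma X\gamma^{-1}$. Put $E'=E\cap V'$. As an $H$-module,
$$
\f g(V')=\f h\oplus\f m\oplus\f g(E'),\qquad \f m\cong\Hom_\F(E',W).
$$
The group $H$ acts trivially on $\f g(E')$ and has no nonzero fixed vector in $\f m$. Since $\f l$ is a submodule containing $\f h$, it contains the $\f m$-component of $X'$, which is $p_WX'|_{E'}$.

This map is injective. Indeed, $X'$ has image $W_1'$ and kernel $(W_1')^\perp$. The kernel meets $E'$ in $V'\cap(V')^\perp=0$, and $p_W$ is injective on $W_1'$. As $H$ spans $\End_\F(W)$ over $\R$, an injective map generates the whole $H$-module $\Hom_\F(E',W)$. Thus $\f m\subset\f l$. Finally, $\f m+[\f m,\f m]$ is a nonzero ideal of the simple Lie algebra $\f g(V')$, so $\f l=\f g(V')$.
\end{proof}

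\begin{proof}[Proof of Theorem~\ref{thm:main}]
The discrete group $\Delta=\Gamma\cap H$ contains a lattice of $H$, so it is itself a lattice. We use induction on $k$, the case $k=0$ being trivial. If $k\in\{1,2\}$, then $k<\rho(W)$, and the assertion follows from Proposition~\ref{prop:uniform} or Proposition~\ref{prop:nonuniform}.

If $k\ge3$, take $V'$ as in Proposition~\ref{prop:enlarge}. By the case of codimension two, $\Gamma\cap G(V')$ is a lattice in $G(V')$. The space $V'$ satisfies \eqref{eq:hyp}: its Witt index is at least three, and in the symmetric case its dimension is at least nine. Its codimension in $V$ is $k-2$, so the induction hypothesis applies.
\end{proof}

\section{Cocompact lattices with two generators}\label{sec:two}

We store the generators of one small lattice in a single matrix and recover their commutators by shifting coordinates. This device comes from the embedding theorem of B.~H.~Neumann and H.~Neumann \cite{NN}.

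\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $G=\SO(f_{p,q};\R)^\circ$ and $\Lambda=G\cap\SO(f_{p,q};\OO_K)$. The other conjugates of $f_{p,q}$ are definite, so $\Lambda$ is a cocompact lattice. Let $e_1,\dots,e_p,e_1',\dots,e_q'$ be the standard basis. Define $t\in\Lambda$ by
$$
te_i=e_{i+1}\quad(i<p),\qquad te_p=(-1)^{p-1}e_1,
$$
and by the same formulas, with $q$ in place of $p$, on the vectors $e_i'$. The signs ensure that $t\in\SO(p)\times\SO(q)\subset G$.

Put $W_0=\langle e_1,e_2,e_3,e_4,e_1',e_2',e_3'\rangle$ and $W_j=t^jW_0$. The space $W_0$ has signature $(4,3)$ and satisfies \eqref{eq:hyp}. The lattice $\Delta_0=\Lambda\cap G(W_0)$ does not depend on $p$ and $q$. By Kazhdan's property (T), it has a finite generating set $s_1,\dots,s_m$, and $[\Delta_0,\Delta_0]$ has finite index in it. Set
$$
n_0=2^{m+3}+4,\qquad c_i=2^{i+2},\qquad a=\prod_{i=1}^m t^{c_i}s_it^{-c_i},
$$
and assume that $p,q\ge n_0$. The spaces $W_j$ with $j\in4\Z$ and $|j|\le2^{m+2}$ are mutually orthogonal. We claim that $\Gamma=\langle a,t\rangle$ has finite index in $\Lambda$.

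The element $a_i=t^{-c_i}at^{c_i}$ is a product of commuting factors supported on the blocks $W_{c_l-c_i}$, $1\le l\le m$. Its factor on $W_0$ is $s_i$. If $i\ne j$, then $c_l-c_i=c_{l'}-c_j$ forces $l=i$ and $l'=j$, by uniqueness of binary expansions. Thus $W_0$ is the only block shared by $a_i$ and $a_j$, and
$$
[a_i,a_j]=[s_i,s_j].
$$
Conjugation by $a_l$ acts on $G(W_0)$ as conjugation by $s_l$. It follows that $\Gamma$ contains the normal closure in $\Delta_0$ of these commutators, which is $[\Delta_0,\Delta_0]$.

By Borel density, the Zariski closure of $\Gamma$ contains every $G(W_j)$. In particular, it contains the one-parameter isometry groups of the planes $\langle e_i,e_{i+1}\rangle$, $\langle e_i',e_{i+1}'\rangle$ and $\langle e_1,e_1'\rangle$, and these generate $G$. So $\Gamma$ is a Zariski dense discrete group containing a lattice of $G(W_0)$. By Theorem~\ref{thm:main} it is a lattice in $G$, and hence has finite index in $\Lambda$.
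\end{proof}

\section{A rank one example}\label{sec:example}

The following standard construction shows that some hypothesis on the rank of $H$ is needed; compare \cite{CV,DGK}. Let $n\ge2$, $p\ge n+1$ and $q\ge2$, and consider the standard subgroups
$$
H=\SO(n,1)^\circ<\SO(n+1,1)^\circ<G=\SO(p,q)^\circ.
$$
Let $\Delta<H$ be a torsion-free cocompact lattice. In $\SO(n+1,1)^\circ$ it is convex cocompact with nonempty domain of discontinuity. Klein's combination theorem gives a Schottky group $F$ of rank two such that $\langle\Delta,F\rangle\cong\Delta*F$ is convex cocompact.

The resulting representation of $\Delta*F$ in $G$ is Anosov, so its small deformations are discrete and faithful \cite{GW}. Keep $\Delta$ fixed, and perturb the two free generators so that they generate a Zariski dense subgroup of $G$. We obtain a Zariski dense discrete group $\Gamma\cong\Delta*F$ containing $\Delta$. It maps onto $\Z$, whereas $G$ has property (T). Hence $\Gamma$ is not a lattice.

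\begin{thebibliography}{99}

\bibitem{BM} Y. Benoist and S. Miquel, \emph{Arithmeticity of discrete subgroups containing horospherical lattices}, Duke Math. J. 169 (2020), 1485--1539.

\bibitem{Bogachev} N. Bogachev, \emph{Proof of the positive trace gap conjecture}, arXiv:2609.29033.

\bibitem{CV} I. Chatterji and T. N. Venkataramana, \emph{Discrete linear groups containing arithmetic groups}, J. \'Ec. polytech. Math. 12 (2025), 1605--1632.

\bibitem{DGK} J. Danciger, F. Gu\'eritaud and F. Kassel, \emph{Combination theorems in convex projective geometry}, arXiv:2407.09439.

\bibitem{DM} S. G. Dani and G. A. Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. 16, Part 1 (1993), 91--137.

\bibitem{Fisher} D. Fisher, \emph{Superrigidity, arithmeticity, normal subgroups: results, ramifications and directions}, arXiv:2003.02956.

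\bibitem{GW} O. Guichard and A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012), 357--438.

\bibitem{Margulis} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{Meiri} C. Meiri, \emph{Generating pairs for finite index subgroups of $\SL_n(\Z)$}, J. Algebra 470 (2017), 420--424.

\bibitem{Morris} D. W. Morris, \emph{Introduction to arithmetic groups}, Deductive Press, 2015.

\bibitem{NN} B. H. Neumann and H. Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. 34 (1959), 465--479.

\bibitem{Oh} H. Oh, \emph{Discrete subgroups generated by lattices in opposite horospherical subgroups}, J. Algebra 203 (1998), 621--676.

\bibitem{Rag} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem{RatnerMeasure} M. Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991), 545--607.

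\bibitem{Ratner} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991), 235--280.

\bibitem{Scharlau} W. Scharlau, \emph{Quadratic and Hermitian forms}, Springer, 1985.

\bibitem{SV} R. Sharma and T. N. Venkataramana, \emph{Generations for arithmetic groups}, Geom. Dedicata 114 (2005), 103--146.

\end{thebibliography}
\end{document}
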